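\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath,mathrsfs}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{problem}{Problem}[section]
\newtheorem{main}{Main Theorem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newenvironment{claim}{\par\medskip\noindent\underline{Claim:}\space}{\par\smallskip}
\newenvironment{claimproof}{\par\noindent\underline{Proof:}\space}{\hfill$\blacksquare$\par\medskip}

\def\pb{\mathbb{P}}
\def\fb{\mathbb{F}}
\def\qb{\mathbb{Q}}
\def\rb{\mathbb{R}}
\def\oc{\mathcal{O}}
\def\ds{\mathscr{D}}
\def\xs{\mathscr{X}}
\def\pf{\mathbf{p}}
\def\ep{\varepsilon}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Pic}{Pic}

\title{\textbf{Seshadri Constants Need Not Be Generically Constant}}
\author{Claude}
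\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Seshadri constant of an ample line bundle takes its largest value outside a countable union of proper subvarieties. We prove that in every dimension at least three this union cannot always be replaced by a finite one. We first compute a nef threshold on blow-ups of a quadric cone, and show that it drops along one hypersurface of the configuration space for each solution of a Pell equation. We then identify this threshold with the Seshadri function of a single polarized threefold, the blow-up of a quadric along disjoint lines. As a consequence, infinitesimal Newton--Okounkov bodies need not be constant on any Zariski open set of flags.
\end{abstract}

\section{Introduction}\label{intro}
Let $L$ be an ample line bundle on a complex projective manifold $X$. Its Seshadri constant at a point $x$, introduced by Demailly \cite{Dem92}, is
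$$
\ep(L,x):=\inf_{C\ni x}\frac{L\cdot C}{\mult_xC}=\max\{\lambda\geq0\mid \mu^*L-\lambda\Theta\mbox{ is nef}\},
$$
where $\mu$ is the blow-up of $x$ and $\Theta$ its exceptional divisor. Since the work of Ein--Lazarsfeld \cite{EL93} and Ein--K\"uchle--Lazarsfeld \cite{EKL95}, much of the theory has concerned its value at a \emph{very general} point, that is, outside a countable union of proper subvarieties. Indeed, each set $\{x\mid\ep(L,x)>\lambda\}$ is Zariski open by the openness of ampleness, so the function $x\mapsto\ep(L,x)$ reaches its supremum $\ep(L,1)$ at a very general point (see \cite[Example 5.1.11]{Laz04} and \cite[Section 2.2]{Primer}). This argument leaves the following question open.

\begin{problem}\label{problem}
Is there always a non-empty Zariski open subset of $X$ on which $\ep(L,x)=\ep(L,1)$?
\end{problem}

Three earlier lines of work bear on it. Oguiso \cite{Ogu02} proved that on a surface the values of $\ep(L,x)$ can accumulate only at $\sqrt{L^2}$, so the answer is positive for surfaces with $\ep(L,1)<\sqrt{L^2}$. Lesieutre \cite{Les14} constructed an $\rb$-divisor on the family of blow-ups of $\pb^2$ at ten points which is nef on the very general fiber and fails to be nef over infinitely many divisors of the base. This is the closest result to ours. It does not decide Problem \ref{problem}, where the variety is fixed, the polarization is integral, and only one point moves. Recently Laface and Ugaglia \cite{LU26} found the first surface with $\ep(L,1)$ irrational, and an infinite series followed in \cite{MMSZ26}. These results concern the very general value itself. To our knowledge, no published example shows that the countable union is needed.

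The same question arises for a finer invariant. An \emph{infinitesimal flag} over $x$ consists of $\Theta$ and a complete flag of linear subspaces in it. The Newton--Okounkov body of $\mu^*L$ for such a flag is called an infinitesimal Newton--Okounkov body of $L$. Lazarsfeld and Musta\c{t}\u{a} \cite[Section 5]{LM09} showed that these bodies coincide for very general choices of the point and the flag.

\begin{problem}\label{problem body}
Do they always coincide on a non-empty Zariski open subset of the variety of infinitesimal flags?
\end{problem}

We answer both problems by computing an example. Throughout the paper we fix an integer $s\geq124$ and set
\begin{equation}\label{constants}
r:=4s,\qquad d:=s(s-2),\qquad \theta:=s-1+\sqrt d.
\end{equation}
Since $d=(s-1)^2-1$, the number $\sqrt d$ is irrational, and the positive integer solutions of the Pell equation $a^2-db^2=1$ are the pairs $(a_k,b_k)$, $k\geq1$, defined by $a_k+b_k\sqrt d=\theta^k$. The rational numbers
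$$
\ep_k:=\frac{d\,b_k}{a_k}=\sqrt{d\,(1-a_k^{-2})}
$$
increase strictly to $\sqrt d$.

\begin{thm}\label{threefold}
Let $X$ be the blow-up of a smooth quadric $Q\subset\pb^4$ along $r$ very general lines of $Q$. Let $H$ be the pull-back of the hyperplane class and $E$ the sum of the exceptional divisors. Then $L:=sH-E$ is ample, and
\begin{itemize}
\item[\rm(i)] $\ep(L,1)=\sqrt d$;
\item[\rm(ii)] for every $k\geq1$ there is a prime divisor $D_k\subset X$ such that $\ep(L,x)\leq\ep_k$ for all $x\in D_k$, with equality at a very general point of $D_k$.
\end{itemize}
\end{thm}

The divisors $D_k$ are pairwise distinct, so their union is Zariski dense. From this we obtain a negative answer to Problem \ref{problem}.

\begin{main}\label{main}
For every $n\geq3$ there are a rational projective manifold $X$ of dimension $n$ and an ample line bundle $L$ on $X$ such that $\ep(L,x)<\ep(L,1)$ along infinitely many prime divisors. In particular, $x\mapsto\ep(L,x)$ is not constant on any non-empty Zariski open subset of $X$.
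\end{main}

We also give an example, of large dimension, which is defined over $\qb$ (Theorem \ref{over Q}). The answer to Problem \ref{problem body} is negative as well.

\begin{main}\label{bodies}
For the pairs $(X,L)$ of Main Theorem \ref{main}, the infinitesimal Newton--Okounkov body of $L$ is not constant on any non-empty Zariski open set of infinitesimal flags.
\end{main}

The idea is to let the point $x$ carry a whole surface with it. The tangent hyperplane at $x$ cuts $Q$ in a cone with vertex $x$, and the lines mark $r$ points on this cone. In Section \ref{cone} we compute a nef threshold on such marked cones. In Section \ref{reduction} we show that it equals $\ep(L,x)$. In Section \ref{moving} we prove that moving $x$, with the lines held fixed, is enough to meet each of the infinitely many hypersurfaces of configurations found in Section \ref{cone}. Problem \ref{problem} remains open for surfaces.

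We work over $\mathbb{C}$, and curves are irreducible and reduced. We use the following standard fact (\cite[Proposition 1.4.14]{Laz04}; see \cite[Section 1]{Les14} for the statement with real coefficients).

\begin{lem}\label{semicontinuity}
In a projective family over an irreducible variety, an $\rb$-Cartier divisor which is nef on one fiber is nef on the very general fiber.
\end{lem}

\section{A Nef Threshold on Blow-ups of the Quadric Cone}\label{cone}

The blow-up of a quadric cone at its vertex is the Hirzebruch surface $\fb_2$. Let $Z$ be its negative section, $F$ the class of a fiber, and $h:=Z+2F$ the pull-back of the hyperplane class. Let $\Sigma$ be the smooth irreducible variety of $r$-tuples $\pf=(p_1,\ldots,p_r)$ of distinct points of $\fb_2\setminus Z$. We denote by $V_\pf$ the blow-up of $\fb_2$ at these points, by $e_i$ the exceptional curves, and we put $e:=\sum e_i$. The classes $Z,F,e_1,\ldots,e_r$ form a basis of $\Pic(V_\pf)$, and the canonical class is $K=-2h+e$. We set
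$$
A:=sh-e.
$$
From $h^2=2$, $h\cdot Z=0$ and $e^2=-4s$ we get
\begin{equation}\label{products}
A^2=2d,\qquad Z^2=-2,\qquad A\cdot Z=K\cdot A=K\cdot Z=0.
\end{equation}
We want to know for which $\lambda\geq0$ the class $A-\lambda Z$ is nef. Its square is $2(d-\lambda^2)$, so a necessary condition is $\lambda\leq\sqrt d$. Further conditions come from the classes
$$
\alpha_k:=b_kA-a_kZ,
$$
which satisfy
\begin{equation}\label{roots}
\alpha_k^2=-2,\qquad K\cdot\alpha_k=0,\qquad (A-\lambda Z)\cdot\alpha_k=2a_k(\ep_k-\lambda).
\end{equation}
Since $h$ is nef and $h\cdot\alpha_k=2sb_k>0$, neither $-\alpha_k$ nor $K-\alpha_k$ is effective. By Serre duality and Riemann--Roch we therefore have, for every $\pf\in\Sigma$,
\begin{equation}\label{euler}
h^2(K+\alpha_k)=h^2(\alpha_k)=0,\qquad h^0(\alpha_k)=h^1(\alpha_k).
\end{equation}

We first show that $(-1)$-curves impose no condition. The proof is a descent by de Jonqui\`eres transformations, carried out numerically.

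\begin{lem}\label{minus one}
If $C\in\Pic(V_\pf)$ satisfies $C^2=K\cdot C=-1$ and $C\cdot F\geq0$, then $(A-\sqrt d\,Z)\cdot C\geq0$.
\end{lem}
\begin{proof}
Write $C=uZ+(u+v)F-\sum m_ie_i$. Then $u=C\cdot F\geq0$, $Z\cdot C=v-u$, and the two equations on $C$ read
\begin{equation}\label{system}
\sum m_i=2(u+v)-1,\qquad \sum m_i^2=2uv+1.
\end{equation}
Hence $A\cdot C=(s-2)(u+v)+1$. Put $c:=\theta/(\theta-1)$, so that $c=1+c/\theta>1$. Using $\theta^{-1}=s-1-\sqrt d$ we find
$$
(A-\sqrt d\,Z)\cdot C=(\theta-1)u-(1-\theta^{-1})v+1=(1-\theta^{-1})(\theta u+c-v).
$$
It is thus enough to prove that every integer solution $(u,v,(m_i))$ of (\ref{system}) with $u\geq0$ satisfies $v\leq\theta u+c$. We argue by induction on $u$.

If $u=0$, then $\sum m_i^2=1$, so $2v-1=\pm1$ and $v\leq1$. Let $u>0$. We may assume that $v>\theta u+1$. Set
$$
w:=(2s-2)u+1-v=(\theta+\theta^{-1})u+1-v,
$$
so that $w<u/\theta<u$. Since $r=4s$, the equations (\ref{system}) give
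$$
\sum(u-m_i)=2(u+w)-1,\qquad \sum(u-m_i)^2=2uw+1.
$$
The second identity forces $w\geq0$. Thus $(w,u,(u-m_i))$ is a solution of (\ref{system}) with $0\leq w<u$, and by induction $u\leq\theta w+c$. It follows that
$$
v=(\theta+\theta^{-1})u+1-w\leq\theta u+1+c/\theta=\theta u+c.\qedhere
$$
\end{proof}

Next we specialize the points to an anticanonical curve. This is a classical device; see \cite{Har97}, and \cite[Section 3]{Les14} for a use close to ours. Fix a smooth curve $B\in|2h|=|-K_{\fb_2}|$. It has genus one and is disjoint from $Z$, and $h\cdot B=4$. For $\eta\in\Pic^0(B)$ set
$$
\Sigma(\eta):=\Big\{\pf\in\Sigma\cap B^r\ \Big|\ \oc_B\big(sh-\textstyle\sum p_i\big)\simeq\eta\Big\}.
$$
This is a non-empty open subset of a fiber of the sum map $B^r\rightarrow\Pic^r(B)$, so it is irreducible. For $\pf\in\Sigma(\eta)$ the strict transform of $B$, again denoted by $B$, belongs to $|-K|$, and
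\begin{equation}\label{restriction}
\oc_B(bA-aZ)\simeq\eta^{b}\qquad\mbox{for all integers }a,b.
\end{equation}

\begin{lem}\label{anticanonical}
Let $\pf$ be a very general point of $\Sigma(\eta)$.
\begin{itemize}
\item[\rm(i)] If $\eta$ is not torsion, then $A-\sqrt d\,Z$ is nef on $V_\pf$.
\item[\rm(ii)] If $\eta$ has order exactly $b_k$, then $A-\ep_kZ$ is nef and $\alpha_k$ is effective on $V_\pf$.
\end{itemize}
\end{lem}
\begin{proof}
We begin by listing the curves $C$ with $C^2=-2$ and $K\cdot C=0$. Such a curve differs from $B$, because $K\cdot B=4s-8\neq0$. It is therefore disjoint from $B$, and $\oc_B(C)$ is trivial. Write its class as $uZ+yF-\sum m_ie_i$. If we translate $p_i$ and $p_j$ by opposite elements $\pm\xi$ of $\Pic^0(B)$, then $\eta$ is unchanged, while the restriction of this class to $B$ changes by $(m_j-m_i)\xi$. Hence a given class whose multiplicities $m_i$ are not all equal restricts trivially to $B$ only over a proper closed subset of $\Sigma(\eta)$. There are countably many classes and $\pf$ is very general, so all the $m_i$ are equal to one integer $b$.

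Now $K\cdot C=0$ gives $y=2sb$, that is, $C\sim bA-aZ$ for some integer $a$, and $C^2=-2$ gives $a^2-db^2=1$. We have $2sb=h\cdot C\geq0$. If $b=0$, then $C=Z$. If $b>0$, then $2a=Z\cdot C\geq0$, so $(a,b)=(a_j,b_j)$ for some $j$. By (\ref{restriction}) we conclude that
\begin{equation}\label{list}
C=Z,\qquad\mbox{or}\qquad C\sim\alpha_j\ \mbox{ for some $j$ with }\ \eta^{b_j}\simeq\oc_B.
\end{equation}

Let $\lambda:=\sqrt d$ in case (i) and $\lambda:=\ep_k$ in case (ii), and put $D:=A-\lambda Z$. Since $D^2\geq0$ and $D\cdot h>0$, the Hodge index theorem shows that $D\cdot C\geq0$ for every curve with $C^2\geq0$. Moreover $D\cdot B=0$ and $D\cdot Z=2\lambda>0$. Let $C\neq B,Z$ be a curve with $C^2<0$. Then $K\cdot C=-B\cdot C\leq0$, so by adjunction $(C^2,K\cdot C)$ is $(-1,-1)$ or $(-2,0)$. In the first case $Z\cdot C\geq0$, and Lemma \ref{minus one} gives
$$
D\cdot C\geq(A-\sqrt d\,Z)\cdot C\geq0.
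$$
By (\ref{list}), the second case cannot occur in (i). In (ii) it gives $C\sim\alpha_j$ with $b_k\mid b_j$, hence $j\geq k$, and $D\cdot C\geq0$ by (\ref{roots}). Thus $D$ is nef.

Finally, in case (ii) the isomorphism (\ref{restriction}) yields an exact sequence
$$
0\rightarrow\oc(K+\alpha_k)\rightarrow\oc(\alpha_k)\rightarrow\oc_B\rightarrow0.
$$
By (\ref{euler}) the map $H^1(\alpha_k)\rightarrow H^1(\oc_B)\neq0$ is surjective, and so $h^0(\alpha_k)=h^1(\alpha_k)>0$.
\end{proof}

The configurations lying on an anticanonical curve have large codimension in $\Sigma$, but the effectivity of $\alpha_k$ propagates from them along a hypersurface. Set
$$
\Sigma_k:=\{\pf\in\Sigma\mid h^0(V_\pf,\alpha_k)>0\}.
$$
By (\ref{euler}) and the theorem on cohomology and base change, the cohomology of $\alpha_k$ on the surfaces $V_\pf$ is computed, locally on $\Sigma$, by a map between two free modules of the same rank. Hence $\Sigma_k$ is locally the zero set of a determinant. It is not all of $\Sigma$, by Lemma \ref{anticanonical}(i) and the inequality $(A-\sqrt d\,Z)\cdot\alpha_k<0$. It contains the configurations of Lemma \ref{anticanonical}(ii). Therefore it is non-empty of pure codimension one. We choose an irreducible component $S_k$ of $\Sigma_k$ through one of those configurations. We have proved:

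\begin{thm}\label{surface theorem}
The class $A-\sqrt d\,Z$ is nef on $V_\pf$ for some $\pf\in\Sigma$. For every $k\geq1$, the component $S_k$ of $\Sigma_k$ is a prime divisor of $\Sigma$ with the following properties:
\begin{itemize}
\item[\rm(i)] $A-\ep_kZ$ is nef on $V_\pf$ for some $\pf\in S_k$;
\item[\rm(ii)] $A-\lambda Z$ is not nef on $V_\pf$ for any $\pf\in S_k$ and any $\lambda>\ep_k$.
\end{itemize}
\end{thm}

\begin{rem}
The surfaces $V_\pf$ deform to blow-ups of $\pb^1\times\pb^1$. Irrational nef classes of square zero on very general such blow-ups are studied in \cite{DR24,LU26,MMSZ26}, and the mechanism by which infinitely many $(-2)$-classes destroy the nefness of such a class is that of \cite{Les14}. What we need in addition is that the irrational coefficient sits on a single effective curve $Z$, which will be the trace of $\Theta$.
\end{rem}

\section{Reduction to the Tangent Hyperplane Section}\label{reduction}

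Fix a smooth quadric $Q\subset\pb^4$. The lines of $Q$ are parametrized by an irreducible threefold, and those through a given point by a smooth conic. For $x\in Q$, the tangent hyperplane section $Q_x$ is a quadric cone with vertex $x$, swept out by the lines through $x$. In particular $p\in Q_x$ if and only if $x\in Q_p$. Every line contained in $Q_x$ passes through $x$. Consequently:
\begin{equation}\label{one point}
\mbox{a line $\ell\subset Q$ with $x\notin\ell$ meets $Q_x$ transversally in exactly one point.}
\end{equation}

Let $T$ be the irreducible variety of $r$-tuples $t=(\ell_1,\ldots,\ell_r)$ of pairwise disjoint lines of $Q$. Let $\pi:X_t\rightarrow Q$ be the blow-up of these lines, with exceptional divisors $E_i$, and let $H$, $E=\sum E_i$ and $L=sH-E$ be as in Theorem \ref{threefold}. We shall need the condition
\begin{equation}\label{condition}
\tfrac{s}{2}H-E\ \mbox{ is ample on }X_t.\tag{$\bigstar$}
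\end{equation}
It defines a Zariski open subset $T_{\rm amp}\subset T$, and it implies that $L$ is ample.

\begin{lem}\label{ample}
The set $T_{\rm amp}$ is not empty.
\end{lem}
\begin{proof}
Let $N:=\lceil s/4\rceil$ and take general hyperplane sections $Y_1,\ldots,Y_N$ of $Q$. They are smooth quadric surfaces, any two meet in a smooth conic, and any three meet in a finite set. Since $16N\geq r$, we can choose $r$ lines by taking at most $16$ lines from one ruling of each $Y_j$. A line chosen on $Y_i$ meets $Y_j$ in just one point when $j\neq i$. Choosing the lines successively, we can therefore make them pairwise disjoint. Let $t\in T$ be the resulting tuple.

Let $E^{(j)}$ be the sum of the exceptional divisors over the lines chosen on $Y_j$. The strict transform of $Y_j$ has class $H-E^{(j)}$. Each $H-E_i$ is globally generated, so $16H-E^{(j)}$ is nef. A curve $C\subset X_t$ which is not contracted by $\pi$ lies on at most two of these strict transforms. Hence $E^{(j)}\cdot C\leq H\cdot C$ for all but at most two indices $j$, and $E^{(j)}\cdot C\leq16\,H\cdot C$ for the others. Summing, we get $E\cdot C\leq(N+30)\,H\cdot C$. A contracted curve has $H\cdot C=0$ and $E\cdot C=-1$. Thus $(N+30)H-E$ is nef.

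Since $mH-E$ is ample for $m\gg0$, it is ample for every real $m>N+30$. Finally $N+30\leq\frac{s+3}{4}+30<\frac s2$, because $s\geq124$.
\end{proof}

Consider the open subset
$$
W:=\{(t,x)\in T\times Q\mid x\notin\ell_1\cup\ldots\cup\ell_r\}.
$$
For $(t,x)\in W$ we regard $x$ as a point of $X_t$. Let $\widetilde X$ be the blow-up of $X_t$ at $x$, with exceptional divisor $\Theta$, and let $V_{t,x}\subset\widetilde X$ be the strict transform of $Q_x$. We omit pull-backs from the notation. By (\ref{one point}), $V_{t,x}$ is the blow-up of the cone $Q_x$ at its vertex and at the $r$ distinct smooth points $\ell_i\cap Q_x$. It is thus one of the surfaces of Section \ref{cone}, and these surfaces form a smooth projective family over $W$. The classes $H,\Theta,E_i$ restrict to $h,Z,e_i$, so that
$$
(L-\lambda\Theta)|_{V_{t,x}}=A-\lambda Z.
$$
The cone $Q_x$ has multiplicity two at $x$ and contains none of the $\ell_i$. Hence $V_{t,x}\sim H-2\Theta$, and
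\begin{equation}\label{decomposition}
L-\lambda\Theta\equiv\tfrac{\lambda}{2}\,V_{t,x}+\Big(\big(s-\tfrac\lambda2\big)H-E\Big).
\end{equation}
Suppose that (\ref{condition}) holds and that $0\leq\lambda\leq s$. Then the last term of (\ref{decomposition}) is nef on $\widetilde X$, so every curve on which $L-\lambda\Theta$ is negative lies on $V_{t,x}$. In this range, $L-\lambda\Theta$ is therefore nef if and only if $A-\lambda Z$ is nef. For $\lambda>s$ neither class is nef, because $(A-\lambda Z)^2<0$. This proves:

\begin{thm}\label{reduction theorem}
For every $(t,x)\in W$ with $t\in T_{\rm amp}$, we have on $X_t$
$$
\ep(L,x)=\max\{\lambda\geq0\mid A-\lambda Z\mbox{ is nef on }V_{t,x}\}\leq\sqrt d.
$$
\end{thm}

\section{The Seshadri Function of the Threefold}\label{moving}

We now prove Theorem \ref{threefold}. For fixed $t$, the surfaces $V_{t,x}$ form only a non-complete three-parameter family. We must show that this family meets every divisor $S_k$.

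Fix a point $o\in Q$. Write $Q=G/P$, where $G:={\rm SO}_5(\mathbb{C})$ and the stabilizer $P$ of $o$ is parabolic, hence connected. We identify $\fb_2\setminus Z$ with $Q_o\setminus\{o\}$. Then $P$ acts on $\Sigma$ and preserves $\Sigma_k$. Being connected, it preserves the component $S_k$.

Let $W_o:=\{t\in T\mid(t,o)\in W\}$. By (\ref{one point}) there is a $P$-equivariant morphism
$$
\Phi:W_o\rightarrow\Sigma,\qquad t\mapsto(\ell_1\cap Q_o,\ldots,\ell_r\cap Q_o).
$$
The tuples $(\pf,\ell_1,\ldots,\ell_r)$ with $\pf\in\Sigma$ and $p_i\in\ell_i\subset Q$ form a smooth proper family over $\Sigma$ with fiber $(\pb^1)^r$. The map $t\mapsto(\Phi(t),t)$ identifies $W_o$ with the open subset of this family where the lines avoid $o$ and are pairwise disjoint. Each of these conditions is a non-empty open condition on every fiber. Indeed, only one line through $p_i$ contains $o$; and if $\ell_i$ avoids $p_j$, then by (\ref{one point}) only one line through $p_j$ meets $\ell_i$. Hence $\Phi$ is smooth and surjective with irreducible fibers, and $\Phi^{-1}(S_k)$ is a prime divisor of $W_o$.

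If $(t,x)\in W$ and $g\in G$ sends $x$ to $o$, then $g$ induces an isomorphism $V_{t,x}\simeq V_{\Phi(gt)}$ which respects the classes $Z,F,e_i$. We define
$$
\ds_k:=\{(t,x)\in W\mid\Phi(gt)\in S_k\}.
$$
The condition is independent of the choice of $g$, since $S_k$ is $P$-stable. The map $G\rightarrow Q$ has local sections in the Zariski topology. They identify $W$, locally over $Q$, with a product with fiber $W_o$, and $\ds_k$ with the product with fiber $\Phi^{-1}(S_k)$. Thus $\ds_k$ is closed of codimension one. It is irreducible, being the image of $G\times\Phi^{-1}(S_k)$. Note that, for a given $x$, whether $(t,x)$ belongs to $\ds_k$ depends only on the points $\ell_i\cap Q_x$.

\begin{claim}
The projection $\ds_k\rightarrow T$ is dominant.
\end{claim}
\begin{claimproof}
Suppose that the closure $T'$ of the image is not $T$. The preimage of $T'$ in $W$ is open in $T'\times Q$, so it is an irreducible proper closed subset of $W$. It contains the divisor $\ds_k$, and hence equals it.

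Fix $t\in T'$ and an index $i$. Let $\Omega$ be the irreducible variety of lines of $Q$ disjoint from all the $\ell_j$ with $j\neq i$. For $\ell\in\Omega$, let $t[\ell]\in T$ be obtained from $t$ by replacing $\ell_i$ with $\ell$. The subset
$$
\Omega':=\{\ell\in\Omega\mid t[\ell]\in T'\}
$$
is closed in $\Omega$ and contains $\ell_i$.

Suppose that $\ell\in\Omega'$ and $\ell'\in\Omega$ have a common point $p$. Choose a point $x$ of the surface $Q_p$ which lies on none of the lines of $t[\ell]$ and $t[\ell']$. Then $p\in Q_x$, so $\ell\cap Q_x=\ell'\cap Q_x=\{p\}$. Thus $t[\ell]$ and $t[\ell']$ mark the same points on $Q_x$. Since $(t[\ell],x)\in\ds_k$, we get $(t[\ell'],x)\in\ds_k$, and so $\ell'\in\Omega'$.

Now let $\ell''\in\Omega$ be general. It is disjoint from $\ell_i$ and lies in none of the hyperplanes $\langle\ell_i,\ell_j\rangle$, $j\neq i$. The hyperplane $\langle\ell_i,\ell''\rangle$ cuts $Q$ in a quadric surface $Y$, which is smooth since it contains two disjoint lines. Each $\ell_j$ with $j\neq i$ meets $Y$ in a single point. Hence a general line $\ell'$ in the ruling of $Y$ opposite to that of $\ell_i$ and $\ell''$ belongs to $\Omega$, and it meets both $\ell_i$ and $\ell''$. Applying the previous paragraph twice, we find $\ell''\in\Omega'$. Since $\Omega'$ is closed, $\Omega'=\Omega$.

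We have shown that $T'$ is stable under changing one line within $T$. If all the lines of $t'\in T$ are disjoint from all those of $t$, we can pass from $t$ to $t'$ by $r$ such changes. So $T'$ contains a dense open subset of $T$, a contradiction.
\end{claimproof}

We apply Lemma \ref{semicontinuity} to the family of surfaces $V_{t,x}$, first over $W$ and then over each $\ds_k$. By Theorem \ref{surface theorem} and the surjectivity of $\Phi$, we obtain countably many irreducible closed subsets $R_{j}\subsetneq W$ and $R_{k,j}\subsetneq\ds_k$ such that
\begin{align}
A-\sqrt d\,Z&\ \mbox{ is nef on }V_{t,x}\mbox{ for }(t,x)\in W\setminus\textstyle\bigcup_jR_j,\label{nef generic}\\
A-\ep_kZ&\ \mbox{ is nef on }V_{t,x}\mbox{ for }(t,x)\in\ds_k\setminus\textstyle\bigcup_jR_{k,j}.\label{nef special}
\end{align}
We have $\dim W=\dim T+3$ and $\dim\ds_k=\dim T+2$. By Lemma \ref{ample}, the Claim and the theorem on the dimension of fibers, a very general $t\in T$ has the following properties for all $k$ and $j$:
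\begin{itemize}
\item $t\in T_{\rm amp}$;
\item the fiber of $\ds_k$ over $t$ is non-empty of pure dimension two;
\item the fibers of $R_j$ and of $R_{k,j}$ over $t$ have dimension at most two and at most one respectively.
\end{itemize}

Fix such a $t$ and put $X:=X_t$. Then $L$ is ample. Theorem \ref{reduction theorem} and (\ref{nef generic}) give $\ep(L,x)=\sqrt d$ at a very general point of $X$, which is (i). Let $D_k$ be the closure in $X$ of an irreducible component of the fiber of $\ds_k$ over $t$. By Theorem \ref{reduction theorem} and Theorem \ref{surface theorem}(ii), we have $\ep(L,x)\leq\ep_k$ on $D_k\setminus E$. This inequality defines a Zariski closed subset of $X$, so it holds on all of $D_k$. By (\ref{nef special}) it is an equality at a very general point of $D_k$. This completes the proof of Theorem \ref{threefold}.

\begin{rem}
Here $L^3=2s^3-12s^2+4s>d^{3/2}$, so $\ep(L,1)$ is strictly smaller than the volume bound $\sqrt[3]{L^3}$. On a surface, this would force a positive answer to Problem \ref{problem} by \cite{Ogu02}. Note also that $L-\sqrt d\,\Theta$ is not a rational class. Our example therefore does not decide whether nefness of Cartier divisors is an open condition in complex families, a question discussed in \cite{Les14}.
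\end{rem}

\section{Higher Dimensions and Infinitesimal Newton--Okounkov Bodies}\label{consequences}

To pass from a fiber to a total space we use an elementary observation.

\begin{lem}\label{fiber}
Let $M$ be an ample line bundle on a projective manifold $Y$, let $f:Y\rightarrow\pb^N$ be a morphism, and let $y$ be a point of a smooth irreducible fiber $Y_0$ of positive dimension. For every integer $m\geq\ep(M|_{Y_0},y)$ we have
$$
\ep\big(M\otimes f^*\oc(m),y\big)=\ep(M|_{Y_0},y).
$$
\end{lem}
\begin{proof}
On curves contained in $Y_0$, the bundle $M\otimes f^*\oc(m)$ has the same degree as $M$. If $C\not\subset Y_0$ is a curve through $y$, choose a hyperplane through $f(y)$ not containing $f(C)$. Its pull-back shows that $f^*\oc(1)\cdot C\geq\mult_yC$, so the Seshadri ratio of $C$ is at least $m$.
\end{proof}

Let $(X,L)$ be as in Theorem \ref{threefold}. It is a rational threefold, and it gives the case $n=3$ of Main Theorem \ref{main}. For $n>3$ we apply Lemma \ref{fiber} to the projection $X\times\pb^{n-3}\rightarrow\pb^{n-3}$, with $M:=L\boxtimes\oc(1)$ and $m:=s$. Since $\ep(L,x)\leq\sqrt d<s$ everywhere, we get
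$$
\ep\big(L\boxtimes\oc(s+1),(x,z)\big)=\ep(L,x)
$$
for all $(x,z)$. The Seshadri constant thus drops along each divisor $D_k\times\pb^{n-3}$. A non-empty Zariski open set contains very general points and meets all but finitely many of these divisors. Main Theorem \ref{main} follows.

The very general choice of the lines can be avoided by keeping them as variables.

\begin{thm}\label{over Q}
There are a projective manifold and an ample line bundle on it, both defined over $\qb$, whose Seshadri constant is not constant on the complex points of any non-empty Zariski open subset.
\end{thm}
\begin{proof}
Take $Q$ defined over $\qb$. Then $T_{\rm amp}$, the smooth projective family $\xs\rightarrow T_{\rm amp}$ of the threefolds $X_t$, and the relatively ample bundle $L$ are defined over $\qb$. Embed $T_{\rm amp}$ in some $\pb^N$. A power of $L$, twisted by a power of $\oc_{\pb^N}(1)$, gives an immersion $\xs\rightarrow\pb^{N'}\times\pb^N$. By Hironaka's theorem, the closure of $\xs$ has a projective resolution $Y$ over $\qb$, obtained by blow-ups with centers outside $\xs$. Subtracting a suitable exceptional divisor from the pull-back of a large power of $\oc(1,1)$, we get an ample bundle $M$ on $Y$ with $M|_{X_t}=cL$ for a fixed integer $c>0$ and all $t\in T_{\rm amp}$.

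Since $\xs$ is proper over $T_{\rm amp}$ and dense in $Y$, the $X_t$ are fibers of the induced morphism $f:Y\rightarrow\pb^N$. By Lemma \ref{fiber} and Theorem \ref{reduction theorem}, the Seshadri constant of $M\otimes f^*\oc(cs)$ at a point $(t,x)\in W$ with $t\in T_{\rm amp}$ is $c\,\ep(L|_{X_t},x)$. By Section \ref{moving}, it equals $c\sqrt d$ at a very general point of $W$, and $c\,\ep_k$ at a very general point of the divisor $\ds_k$. These divisors are therefore pairwise distinct, and the conclusion follows as before.
\end{proof}

It remains to treat Newton--Okounkov bodies. K\"uronya and Lozovanu \cite{KL17} proved the following. For an ample line bundle $L$ on a projective manifold of dimension $n$, and any infinitesimal flag over $x$, the constant $\ep(L,x)$ is the largest $\xi$ such that the corresponding body contains the simplex with vertices
$$
0,\quad\xi\mathbf{e}_1,\quad\xi(\mathbf{e}_1+\mathbf{e}_2),\quad\ldots,\quad\xi(\mathbf{e}_1+\mathbf{e}_n),
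$$
where $\mathbf{e}_1,\ldots,\mathbf{e}_n$ is the standard basis of $\rb^n$. In particular the body determines $\ep(L,x)$. The variety of infinitesimal flags is the flag bundle of $T_X$, and its projection to $X$ is an open map. If the body were constant on a non-empty Zariski open set of flags, then $\ep(L,x)$ would be constant on the image of that set, contrary to Main Theorem \ref{main}. This proves Main Theorem \ref{bodies}.

\begin{thebibliography}{MMSZ26}

\bibitem[BDH+09]{Primer} Th.~Bauer, S.~Di Rocco, B.~Harbourne, M.~Kapustka, A.~Knutsen, W.~Syzdek, T.~Szemberg, \emph{A primer on Seshadri constants}, Contemp. Math. \textbf{496} (2009), 33--70.

\bibitem[Dem92]{Dem92} J.-P.~Demailly, \emph{Singular Hermitian metrics on positive line bundles}, in: Complex algebraic varieties (Bayreuth, 1990), Lecture Notes in Math. \textbf{1507}, Springer, 1992, 87--104.

\bibitem[DR24]{DR24} C.~Dionne, M.~Roth, \emph{Seshadri constants on $\pb^1\times\pb^1$, and applications to the symplectic packing problem}, preprint, 2024.

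\bibitem[EKL95]{EKL95} L.~Ein, O.~K\"uchle, R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995), 193--219.

\bibitem[EL93]{EL93} L.~Ein, R.~Lazarsfeld, \emph{Seshadri constants on smooth surfaces}, Ast\'erisque \textbf{218} (1993), 177--186.

\bibitem[Har97]{Har97} B.~Harbourne, \emph{Anticanonical rational surfaces}, Trans. Amer. Math. Soc. \textbf{349} (1997), 1191--1208.

\bibitem[KL17]{KL17} A.~K\"uronya, V.~Lozovanu, \emph{Infinitesimal Newton--Okounkov bodies and jet separation}, Duke Math. J. \textbf{166} (2017), 1349--1376.

\bibitem[LU26]{LU26} A.~Laface, L.~Ugaglia, \emph{Irrational Seshadri constants from dihedral orbits}, arXiv:2609.26521.

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[LM09]{LM09} R.~Lazarsfeld, M.~Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 783--835.

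\bibitem[Les14]{Les14} J.~Lesieutre, \emph{The diminished base locus is not always closed}, Compos. Math. \textbf{150} (2014), 1729--1741.

\bibitem[MMSZ26]{MMSZ26} G.~Malara, {\L}.~Merta, J.~Szpond, M.~Zieli\'nski, \emph{Dihedral reflections and an infinite series of irrational Seshadri constants}, arXiv:2610.01783.

\bibitem[Ogu02]{Ogu02} K.~Oguiso, \emph{Seshadri constants in a family of surfaces}, Math. Ann. \textbf{323} (2002), 625--631.

\end{thebibliography}

\end{document}
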